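\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,margin=1.1in]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}
\def\M{\mathcal M}\def\T{\mathcal T}\def\F{\mathcal F}\def\Sc{\mathcal S}\def\Bc{\mathcal B}
\def\Eb{\mathbf E}\def\Fb{\mathbf F}\def\Kb{\mathbf K}\def\Lb{\mathbf L}\def\Pb{\mathbf P}
\def\bp{\boxplus}\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}

\title{The unitary dual of quantum $SL^+(N,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible unitary representations of the locally compact quantum group $SL^+_\hbar(N,\R)$, for every $N$ and every irrational $\hbar$. They are labelled by a partition of $N$ together with one complex number for each part, lying in an explicit strip. As consequences, the quantum group is of type I and satisfies an analogue of Kirillov's conjecture. The proof rests on an analytic form of Gelfand--Tsetlin theory.
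\end{abstract}

\maketitle

\section*{Introduction}

At $|q|=1$, the split real form of $U_q(\mathfrak{sl}_N)$ has representations in which the Chevalley generators are positive self-adjoint operators. They were studied by Ponsot--Teschner \cite{PT01} for $N=2$ and by Frenkel--Ip \cite{FI14} in general. De Commer, Schrader, Shapiro and Voigt \cite{DCSSV25} recently constructed a locally compact quantum group $SL^+_\hbar(N,\R)$, with $q=e^{\pi i\hbar}$, as a first step towards a category of such representations. They raise the problem of describing its reduced unitary dual. Their construction has been extended to the classical types in \cite{DCJM26}.

The basic question about such a quantum group is what \emph{all} of its unitary representations are. For $N=2$, Maz\'a\v c \cite{Maz26} found a complementary series. He conjectured that it exhausts the unitary dual together with the principal series and the trivial representation. In higher rank, Ip--Tan \cite{IT26} proved that the Frenkel--Ip representations are irreducible, and Ip--Man \cite{IM22} constructed further positive representations. We are not aware of even a conjectural list for $N\geq3$. The main result of this paper answers the question in every rank.

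\begin{thmA}
Let $\hbar>0$ be irrational. The irreducible unitary representations of $SL^+_\hbar(N,\R)$ are classified by the multisets $\{(n_1,z_1),\dots,(n_k,z_k)\}\subseteq\mathbb Z_{>0}\times\C$ which are stable under $(n,z)\mapsto(n,\bar z)$ and satisfy
\[
\sum_i n_i=N,\qquad \sum_i n_iz_i=0,\qquad |\Im z_i|<\pi(1+\hbar).
\]
\end{thmA}

All these representations are constructed explicitly. The trivial one is $\{(N,0)\}$, and the principal series has all $n_i=1$ and all $z_i$ real. For $N=2$, the theorem proves Maz\'a\v c's conjecture at irrational $\hbar$. In general the list has the same shape as the spherical unitary dual of $GL_N(\mathbb Q_p)$, found by Tadi\'c \cite{Tad86}. A real $z_i$ plays the role of a unitary character of $GL_{n_i}$, and a conjugate pair that of a Stein complementary series. We also show that the quantum group is of type I, that irreducible representations stay irreducible on the mirabolic generators, and we obtain the branching law to rank $N-1$. We do not treat rational $\hbar$.

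The plan of the proof, restriction to the mirabolic subgroup followed by induction on $N$, goes back to Kirillov and Bernstein \cite{Ber84}. Our models use Gelfand--Tsetlin difference operators, as written down for the principal series by Gerasimov--Kharchev--Lebedev \cite{GKL05}. The complementary series is reached by analytic continuation, in the manner of Kunze--Stein \cite{KS61}. The main outside input is the spectral theory of the $q$-Toda chain, due to Kharchev--Lebedev--Semenov-Tian-Shansky \cite{KLS02} and Schrader--Shapiro \cite{SS18,SS19}. The new part is exhaustion. An arbitrary unitary representation comes with no common domain for its generators and no Casimir operators. We show that the Serre relations force a Toda chain to appear at each node of the Dynkin diagram. We then construct the quantum determinant as a sesquilinear form, and use it to solve the remaining relation.

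In the \emph{first section}, we characterize products of quantum dilogarithms by difference equations. In the \emph{second section}, we describe unitary representations by generators and relations. In the \emph{third section}, we show how the Toda chain arises from a single operator identity. In the \emph{fourth section}, we construct the representations. In the \emph{fifth section}, we prove the rigidity theorem which drives the induction, and in the \emph{sixth section} we complete the classification.

\textbf{Conventions and notations}: Throughout, $\hbar>0$ is irrational. Hilbert spaces are separable, and inner products are anti-linear in the first variable. Positive operators are self-adjoint and may have a kernel. Commutation is meant in the strong sense, limits of positive operators in the strong resolvent sense, and $\bp$ is the form sum. For a finite multiset $z$, we write $|z|$ for its size and $\sigma(z)$ for its sum. A \emph{test function} is an entire function on $\C^k$ which, for some $\epsilon>0$, is $O(e^{-\epsilon\|\Re z\|^2})$ on every horizontal strip.

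\section{Quantum dilogarithms and their masses}

\subsection{Skew-commuting operators}
Put $q=e^{\pi i\hbar}$, $\tau=2\pi i\hbar$ and $\kappa=\pi(1+\hbar)$. Let $\varphi=\varphi_\hbar$ be the quantum dilogarithm, normalized as in \cite{DCSSV25}. It is unimodular on $\R$ and tends to $1$ as $\Re u\to-\infty$. Its zeros are at $-i\kappa-\tau\N-2\pi i\N$, and its poles at the opposite points. For a constant $C$ of modulus one,
\begin{equation}\label{phi}
\varphi(u-\tau)=(1+q^{-1}e^u)\varphi(u),\qquad\varphi(u)\varphi(-u)=Ce^{iu^2/4\pi\hbar},\qquad\varphi_\hbar(u)=\varphi_{1/\hbar}(u/\hbar).
\end{equation}
Put $\Phi(e^u)=\varphi(u)$ and $\Phi(0)=1$.

For positive $A,B$, write $A\rhd B$ if the support projection of each commutes with the other, and $A^{it}BA^{-it}=e^{2\pi\hbar t}B$ on the common support. We use the same symbol for their logarithms. If $\log A$ and $\log B$ satisfy Weyl relations on the common support, we put $A\star B=\exp(\log A+\log B)$ there, and $A\star B=0$ elsewhere. By \cite[\S1.3]{DCSSV25}, $A\rhd B$ implies
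\begin{equation}\label{rules}
\begin{gathered}
\Phi(A\bp B)=\Phi(B)\Phi(A),\\
\Phi(A)B\Phi(A)^*=B\bp A\star B,\qquad\Phi(B)^*A\Phi(B)=A\bp A\star B.
\end{gathered}
\end{equation}
Pairs $A\rhd B$ are the non-degenerate representations of a single C$^*$-algebra. This is the deformation of $C_0([0,\infty)^2)$ from \cite[\S4.2]{DCSSV25}, which is densely spanned by the products $g(A)h(B)$. Hence the relation $\rhd$ passes to limits, and to images of affiliated elements under representations.

We will use two symmetries. Anti-unitary conjugation reverses $\rhd$ and replaces $\Phi$ by $\Phi^*$. The substitution $(\hbar,A)\mapsto(1/\hbar,A^{1/\hbar})$ preserves $\rhd$ and $\Phi$, and hence form sums of pairs $A\rhd B$. It turns each statement into a \emph{dual} one, in which the shift $\tau$ is replaced by $2\pi i$.

\subsection{Mass families}
\begin{defn}
A \emph{mass set} is a finite multiset $z$ in the strip $|\Im z|<\kappa$ which is stable under complex conjugation. We put $\varphi_z(u)=\prod_i\varphi(z_i+u)$.
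\end{defn}

\begin{lemma}\label{LemMass}
Let $\gamma$ be meromorphic, unimodular on $\R$, and without poles in the lower half plane. Assume $\gamma(u-\tau)=P(q^{-1}e^u)\gamma(u)$ for a polynomial $P$ with $P(0)=1$, and assume a dual equation of the same kind. Then $\gamma$ is a multiple of $\varphi_z$ for a unique mass set $z$, and $P(t)=\prod_i(1+e^{z_i}t)$.
\end{lemma}
\begin{proof}
Fix $u_0$, and let $\nu(r,s)$ be the order of $\gamma$ at $u_0-r\tau-2\pi is$. The difference $\nu(r,s)-\nu(r-1,s)$ is non-negative, independent of $s$, and zero for all but finitely many $r$. The same holds with $r$ and $s$ exchanged. So there are finite lists $r_1\le r_2\le\cdots$ and $s_1\ge s_2\ge\cdots$ with
\[
\nu(r,s)=\#\{i: r_i\le r\}+\#\{i: s_i\le s\}-\nu_0.
\]
We have $\nu\ge0$ in the lower half plane and, by reflection, $\nu\le0$ in the upper one. The regions $r\gg0\gg s$ and $s\gg0\gg r$ meet both half planes, so both lists have length $\nu_0$. Thus $\nu$ is the sum of the divisors of the translates $\varphi(z_i+\cdot)$ with first zero at $(r_i,s_i)$. From $\nu(r_i,s_i)\ge1$ and $\nu(r_i-1,s_i-1)\le-1$ we get $|\Im z_i|<\kappa$. Any other pairing of the two lists produces two points whose imaginary parts differ by at least $2\kappa$. This gives uniqueness, and hence stability under conjugation.

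Only finitely many cosets of $u_0$ contribute. The quotient $\gamma/\varphi_z$ has no zeros or poles, so it has the periods $\tau$ and $2\pi i$. It is therefore constant.
\end{proof}

Difference equations will usually be given in weak form. Let $\gamma\in L^\infty(\R)$, let $p_1,p_2\neq0$ be exponential polynomials, and suppose that $\int\gamma(u)p_1(u)g(u+\tau)du=\int\gamma p_2g\,du$ for all test functions $g$. By the Paley--Wiener theorem, $p_1\gamma$ extends holomorphically to the strip between $\R$ and $\R-\tau$, with boundary value $p_2\gamma$. Iterating, $\gamma$ continues to a meromorphic solution on $\C$. In particular Lemma \ref{LemMass} applies to unimodular weak solutions.

\begin{defn}
A \emph{Baxter family} is a strongly continuous family of commuting unitaries $\gamma(u)$, $u\in\R$, with $\gamma(u)\to1$ as $u\to-\infty$. It is a \emph{mass family} if $\gamma(u)=\varphi_z(u)$, where $z$ is distributed according to a projection-valued measure on mass sets.
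\end{defn}

The mass families with at most one mass are the families $\Phi(e^uA)$ with $A$ positive.

\begin{lemma}\label{LemLim}
If a Baxter family $\gamma$ is a pointwise strong limit of mass families with at most $f$ masses, then it is a mass family with at most $f$ masses. If the masses are real, then so are those of $\gamma$, and every bounded continuous symmetric function of the masses in $[-\infty,\infty)^f$ converges strongly.
\end{lemma}
\begin{proof}
Write $\gamma[g]=\int\gamma(u)g(u)du$. For a unimodular function $\gamma$, the functionals $g\mapsto\gamma[e^{ku}g]$ with $1\le k\le f$ are linearly independent. So the weak equation of Lemma \ref{LemMass}, with $\deg P\le f$, holds if and only if they become dependent after adding $g\mapsto\gamma[g(\cdot+\tau)-g]$. This is the vanishing of determinants in the commuting bounded operators $\gamma[g]$, and it passes to strong limits. The same holds for the dual equation. Now apply Lemma \ref{LemMass} on the joint spectrum of $\gamma$.

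For the last statement, the functions $z\mapsto\varphi_z[g]$ vanish at infinity and separate points. So they generate the symmetric part of $C_0([-\infty,\infty)^f)$.
\end{proof}

\section{Unitary representations by generators and relations}

For positive $A,B$, we write $S(A,B)$ if there is a positive $C$ with $A\rhd C\rhd B$ and
\begin{equation}\label{serre}
\Phi(aA)\Phi(bB)=\Phi(bB)\Phi(abC)\Phi(aA),\qquad a,b>0.
\end{equation}
By \eqref{rules}, this identity is equivalent to $\Phi(bB)^*A\Phi(bB)=A\bp bC$. The relation $S$ passes to limits, by Lemma \ref{LemLim}. It holds, with $C=A\star B_1$, whenever
\begin{equation}\label{std}
B=B_0\bp B_1,\qquad A\rhd B_1\rhd B_0,\qquad A\text{ commutes with }B_0.
\end{equation}

\begin{defn}
A \emph{positive system of size $N$} consists of commuting strictly positive operators $D_1,\dots,D_N$ and positive operators $E_j,F_j$, $1\le j<N$, such that:
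\begin{enumerate}
\item[(R1)] $D_j\rhd E_j\rhd D_{j+1}\rhd F_j\rhd D_j$, and the other $D_k$ commute with $E_j$ and $F_j$;
\item[(R2)] $E_j$ commutes with $F_k$ for $j\ne k$, while $E_j,E_k$ commute and $F_j,F_k$ commute for $|j-k|>1$;
\item[(R3)] $S(E_j,E_{j+1})$ and $S(F_{j+1},F_j)$;
\item[(R4)] $\Phi(aF_j)\Phi(abD_{j+1})\Phi(bE_j)=\Phi(bE_j)\Phi(abD_j)\Phi(aF_j)$ for $a,b>0$.
\end{enumerate}
\end{defn}

By \eqref{rules}, (R4) for the quadruple $(E,F,D,D')=(E_j,F_j,D_j,D_{j+1})$ says
\begin{equation}\label{EF}
\Phi(aF)(E\bp aD')\Phi(aF)^*=E\bp aD,\qquad a>0.
\end{equation}
Anti-unitary conjugation followed by $E_j\leftrightarrow F_j$ preserves all the relations.

\begin{theorem}\label{TheoPres}
Unitary representations of $SL^+_\hbar(N,\R)$ correspond bijectively to positive systems of size $N$ with $D_1\cdots D_N=1$, and the intertwiners are the same.
\end{theorem}
\begin{proof}
We use the notation of \cite{DCSSV25}. So $M=L_\hbar(B_N^-)$ and $\hat M=L_\hbar(B_N^+)$ are the two Borel quantum groups, and $\F\in M\bar\otimes\hat M$ is the Fock--Goncharov flip. Let $B$ be the Cartan matrix.

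For a word $\mathbf i=(i_1,\dots,i_\ell)$, let $M_{\mathbf i}$ be the twisted group von Neumann algebra of the skew-symmetric space with basis $\lambda_s,\alpha_k$, where
\[
(\lambda_s,\lambda_t)=0,\qquad(\alpha_k,\lambda_s)=\delta_{s,i_k},\qquad(\alpha_k,\alpha_l)=-\tfrac12B_{i_ki_l}\quad(k<l).
\]
Given commuting strictly positive $\Kb_s$ and positive $\Eb_r$ with $\Kb_s^{it}\Eb_r\Kb_s^{-it}=e^{-\pi\hbar B_{rs}t}\Eb_r$, put
\[
V_{\mathbf i}=\exp\Big(\frac i{2\pi\hbar}\sum_s\lambda_s\otimes\log\Kb_s\Big)\prod_k^{\longrightarrow}\Phi(e^{\alpha_k}\otimes\Eb_{i_k}).
\]
Define $D_j$ and $E_s$ by $\prod D_j=1$, $\Kb_s=(D_{s+1}/D_s)^{1/2}$ and $E_s=\Eb_s\star D_s^{1/2}$.

By \cite[\S\S3.2, 4.3]{DCSSV25}, $M=M_{\mathbf w}$ for a reduced word $\mathbf w$ of the longest element, and $\F=V_{\mathbf w}$ for the standard generators of $\hat M$. Moreover, the first leg of $\F$ is a tensor product of \emph{elementary} representations. In a toral one, $\F$ becomes $\exp(\frac i{2\pi\hbar}\lambda_s\otimes\log\Kb_s)$. In the others, it becomes this operator times $\Phi(e^\alpha\otimes\Eb_s)$.

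\emph{Step 1: the unitary corepresentations of $M$ are exactly the $V_{\mathbf w}$ for which $(D_j,E_s)$ satisfy \textup{(R1)--(R3)}.}

Let $\hat A$ be the C$^*$-algebra of the second leg of $\F$. The character of \cite[\S4.2]{DCSSV25} with $\Eb_s\mapsto0$ and $\Kb_s\mapsto1$ is a bounded counit on $\hat A$. By coamenability \cite{BT03}, every unitary corepresentation is $(\mathrm{id}\otimes\pi)\F$ for a representation $\pi$ of $\hat A$. The elementary representations show that $\Kb_s$ and $\Eb_s$ are affiliated with $\hat A$. So it suffices to check the relations for the standard generators, where (R1) and (R2) are immediate. By \cite[\S2.3]{DCSSV25}, mutations commuting with the $\Kb_t$ bring $\Eb_s$ and $\Eb_{s+1}$ to the monomial and binomial attached to the braid word $\sigma_2\sigma_1\sigma_2$. Then $E_s,E_{s+1}$ have the form \eqref{std}, which gives (R3).

Conversely, assume the relations. Moving the exponential factors to the left shows that $V_{\mathbf w,13}V_{\mathbf w,23}$ is the image of $V_{\mathbf{ww}}$ under a normal embedding $M_{\mathbf{ww}}\to M\bar\otimes M$. The word $\mathbf{ww}$ reduces to $\mathbf w$ by commutations, braid moves and moves $ss\mapsto s$. We claim that for each move $\mathbf i\mapsto\mathbf i'$ there is a normal homomorphism $M_{\mathbf i'}\to M_{\mathbf i}$, independent of $(\Kb,\Eb)$, which sends $V_{\mathbf i'}$ to $V_{\mathbf i}$.

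For commutations this is (R2). For $ss\mapsto s$, with variables $c\rhd a$, we have $\Phi(a\otimes\Eb_s)\Phi(c\otimes\Eb_s)=\Phi((a\bp c)\otimes\Eb_s)$, and $\Phi(c\star a^{-1})$ conjugates $a$ to $a\bp c$. For a braid move, first conjugate by $\exp(\frac{-i}{4\pi\hbar}\sum_s\lambda_s\otimes\log D_s)$. The factors for the letters $s,s+1,s$ then involve $a\otimes E_s$, $b\otimes E_{s+1}$ and $c\otimes E_s$, where $b\rhd c\rhd a$ and $a,b$ commute. Put $x=c\star a^{-1}$. By \eqref{serre} and \eqref{rules},
\begin{align*}
\Phi(x)^*\,\Phi(aE_s)\Phi(bE_{s+1})\Phi(cE_s)\,\Phi(x)&=\Phi(x)^*\,\Phi(bE_{s+1})\Phi(abC)\Phi((a\bp c)E_s)\,\Phi(x)\\
&=\Phi((b\bp b\star x)E_{s+1})\Phi(abC)\Phi(aE_s)\\
&=\Phi((b\star x)E_{s+1})\Phi(aE_s)\Phi(bE_{s+1}).
\end{align*}
The triple $(b\star x,a,b)$ has the commutation relations of the letters $s+1,s,s+1$. Also, $x$ commutes with the $\lambda_t$ and with the variables of all other letters. So we obtain an isomorphism of the required kind, which proves the claim.

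Hence there is a normal homomorphism $\Delta'$, independent of $(\Kb,\Eb)$, with $(\Delta'\otimes\mathrm{id})V_{\mathbf w}=V_{\mathbf w,13}V_{\mathbf w,23}$. Taking $V_{\mathbf w}=\F$ shows that $\Delta'$ is the coproduct.

\emph{Step 2: the double.} Unitary corepresentations of the Drinfeld double \cite{BV05} are the products $U_{13}V_{23}$ of corepresentations $U$ of $\hat M$ and $V$ of $M$ which satisfy
\begin{equation}\label{YD}
V_{23}\F_{21}U_{13}^*=U_{13}^*\F_{21}V_{23}.
\end{equation}
The formulas in \cite[\S\S2.4, 2.5]{DCSSV25} show that $\F$ is invariant under exchanging its legs together with the identification of $M$ and $\hat M$ which reverses the Dynkin diagram. So Step 1 describes $U^*$ by operators $\Lb_s,\Fb_s$.

The identity \eqref{YD} is stable under tensor products in each of the first two legs. So it is equivalent to its images in pairs of elementary representations. The toral ones say that $\Kb_s\Lb_s$ commutes with all generators. In the other pairs, we move the exponential factors to the left. What remains is that $\Eb_t$ commutes with $\Fb_s$ for $s\ne t$, and that
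\begin{equation}\label{untw}
\Phi(a\Fb_s)\Phi(ab\Kb_s)\Phi(b\Eb_s)=\Phi(b\Eb_s)\Phi(ab\Lb_s)\Phi(a\Fb_s),\qquad a,b>0.
\end{equation}

The algebra $L^\infty(SL^+_\hbar(N,\R))$ is generated by the two unipotent parts and the diagonal torus \cite[\S8]{DCSSV25}. It contains the first leg of $U_{13}V_{23}$ exactly when $\Lb_s=\Kb_s^{-1}$. In that case put $F_s=\Fb_s\star D_{s+1}^{1/2}$. Step 1 gives (R1)--(R3) for the $F_s$. The commutation of $\Eb_t$ with $\Fb_s$ becomes that of $E_t$ with $F_s$. Finally, \eqref{untw} becomes (R4) after conjugating by a Gaussian in $\log\Kb_s$ and absorbing powers of $D_sD_{s+1}$ into $a$ and $b$.
\end{proof}

\section{Baxter families and the Toda chain}

\subsection{Raising operators}
\begin{defn}
Let $\gamma$ be a Baxter family. Positive operators $E$ and $F$ are called \emph{raising} and \emph{lowering} for $\gamma$ if, for all $u$,
\[
\gamma(u)E\gamma(u)^*=E\bp e^uE_1\ \text{ with }E_1\rhd E,\qquad\gamma(u)^*F\gamma(u)=F\bp e^uF_1\ \text{ with }F\rhd F_1.
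\]
\end{defn}

Anti-unitary conjugation, combined with $\gamma\mapsto\gamma^*$, exchanges the two notions. The next lemma is an operator version of one step of a Stieltjes continued fraction.

\begin{lemma}\label{LemStrip}
Let $E$ be raising for $\gamma$. Then $\ker E$ reduces $\gamma$ and lies in $\ker E_1$. Put $A=E_1\star E^{-1}$. Then $V(u)=\Phi(e^uA)^*\gamma(u)$ is a Baxter family commuting with $E$, and $A$ is raising for $V$.
\end{lemma}
\begin{proof}
We use the parameter $c=e^u$. All the operators $\gamma(c)E\gamma(c)^*$ have kernel $\ker E\cap\ker E_1$. So this space is invariant under $\gamma(c)\gamma(c')^*$, hence under $\gamma(c)^{\pm1}$, and it equals $\ker E$. We may now assume that $E$ is injective. By \eqref{rules}, $V(c)$ commutes with $E$.

Conjugating $\gamma(a)\gamma(c)=\gamma(c)\gamma(a)$ by $E^{it}$ replaces $A$ by $sA$, for any $s>0$. Letting $s\to0$ shows that the $V(c)$ commute. With $A(c)=V(c)AV(c)^*$, the identity then reads
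\begin{equation}\label{func}
\Phi(saA)\Phi(scA(a))=\Phi(scA)\Phi(saA(c)).
\end{equation}
So $\Phi(tA)^*\Phi(tA(c))$ is a function $W(tc)$ of $tc$ alone, and $W(t)=\lim_{c\to\infty}\Phi(tA(c)/c)$. By Lemma \ref{LemLim}, the limit $A_1=\lim A(c)/c$ exists, and $\Phi(tA(c))=\Phi(tA)\Phi(tcA_1)$. By \eqref{rules}, it remains to prove $A_1\rhd A$.

The operators $E_1(c)=\gamma(c)E_1\gamma(c)^*$ also satisfy \eqref{func}, as one sees by conjugating $\Phi(sE)$ with $\gamma(a)\gamma(c)$ in both orders. So $\Phi(tE_1(c))=\Phi(tE_1)\Phi(tcE_2)$ with $E_2=\lim E_1(c)/c$. Dividing $E_1(c)\rhd E\bp cE_1$ by $c$ gives $E_2\rhd E_1$ in the limit. Thus $E_1$ is raising and its kernel reduces $\gamma$, so we may assume that $A$ is injective. Now
\[
E\star A(c)=\Phi(cA)^*(E_1\bp cE_2)\Phi(cA).
\]
Put $s=e^{2\pi\hbar t}$. Since $A\rhd E_1$ and $E_2\rhd E_1$, conjugation by $E_1^{it}$ replaces $c$ by $c/s$ in this operator. Conjugation by $E^{-it}$ multiplies it by $s$, and conjugation by $A^{it}$ multiplies $E$ by $s$. Hence $A^{it}A(c)A^{-it}=A(c/s)$. Dividing by $c$ and letting $c\to\infty$ gives $A_1\rhd A$.
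\end{proof}

For $m\ge1$, let $\T_m$ be the irreducible representation of self-adjoint operators
\[
y_{2m-1}\rhd\cdots\rhd y_1\rhd y_0,
\]
with all other pairs commuting. Put
\[
Q(u)=\varphi(y_1+u)\cdots\varphi(y_{2m-1}+u),\qquad X=e^{y_0},\qquad Y=e^{-y_0-y_2-\dots-y_{2m-2}}.
\]
The same chain can be read from the other end. With $x_0=\log Y$ and $x_i=y_{2m-i}$, we have $x_0\rhd x_1\rhd\cdots\rhd x_{2m-1}$. On $\T_0=\C$ we put $Q=1$ and $X=Y=0$.

\begin{prop}\label{PropChain}
Let $\gamma=\varphi_z$ be a mass family on $\M$ with $f$ masses, and put $K=e^{\sigma(z)}$. Let $E$ be raising, with $K\rhd E$. Then
\[
\M=\bigoplus_{m\le f}\T_m\otimes\M_m,\qquad\gamma=Q\otimes\gamma',\qquad E=X\otimes1,
\]
where $\gamma'$ is a mass family. The operators $\gamma$ and $E$ generate the von Neumann algebra $\bigoplus\Bc(\T_m)\bar\otimes W^*(\gamma')$. The same holds for a lowering operator $F$ with $F\rhd K$, with $Y$ in place of $X$.
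\end{prop}
\begin{proof}
Put $V_0=\gamma$ and $A_0=E$. Lemma \ref{LemStrip} produces Baxter families $V_k$ and raising operators $A_k$ with
\[
V_{k-1}(u)=\Phi(e^uA_k)V_k(u),\qquad A_k\rhd A_{k-1}.
\]
Here $A_{k-1}$ commutes with $V_k$ and only rescales $A_k$. So it commutes with $A_{k+1}$ and with all later operators. Likewise, $K$ commutes with every $V_k$ and with $A_1,A_2,\dots$. The supports of the $A_k$ decrease and reduce everything. Each $V_k$ is a limit of conjugates of $V_{k-1}$, obtained by scaling $A_k$ to zero. So it is a mass family by Lemma \ref{LemLim}.

On the support of $A_1$, the operator $K'=K\star A_1^{-1}$ commutes with $A_1$ and $V_2$, and $K'\rhd A_2$. Scaling $A_2$ to zero with $K'$ shows that $\Phi(e^uA_1)V_2(u)$ has at most $f$ masses. So $V_2$ has at most $f-1$ masses there. Repeating the argument with $(V_2,A_2,K')$ gives $A_{2f+1}=0$.

Consider the summand where $A_0,\dots,A_n$ are injective and $A_{n+1}=0$. There $V_n$ commutes with all $A_k$. If $n$ were even, then $A_1,\dots,A_n$ would generate a type I factor. Since $K$ commutes with this factor and is affiliated with $W^*(\gamma)$, it would be affiliated with $W^*(V_n)$. This contradicts $K\rhd A_0$. So $n=2m-1$, and we conclude by the Stone--von Neumann theorem.
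\end{proof}

\subsection{Spectral theory}
Put $\mu_{jk}=\mu_j-\mu_k$, and
\[
\rho(\mu)=\prod_{j<k}4\sinh\frac{\mu_{jk}}2\sinh\frac{\mu_{jk}}{2\hbar},\qquad\alpha_j(\mu)=\prod_{k\ne j}\frac i{2\sinh(\mu_{jk}/2)}.
\]
Let $T_j$ be the shift $\mu_j\mapsto\mu_j+\tau$. Let $\mathsf S$ be the double sine function, which satisfies $\mathsf S(x-\tau)=2i\sinh(x/2)\mathsf S(x)$ and the dual equation. It has a simple pole at $0$, and $1/(x\mathsf S(x))$ is holomorphic for $\Im x>-2\kappa$, with at most exponential growth on horizontal strips.

\begin{theorem}[\cite{KLS02,SS18,SS19}]\label{TheoToda}
On the symmetric functions in $L^2(\R^m,\rho)$, there is a strictly positive operator $X$ which is raising for $\varphi_\mu$, satisfies $e^{\sigma(\mu)}\rhd X$, and has the following properties.
\begin{enumerate}
\item[(a)] Symmetric test functions lie in the domain of $X$, and $Xg=\sum_j\alpha_jT_jg$ for them. The dual statement holds for $X^{1/\hbar}$.
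\item[(b)] Let $\bar X$ be the complex conjugate of $X$. Then $\Phi(\bar X)$ has the kernel
\[
k(\mu,\mu')=C_m\exp\Big(\frac{x^2-2i\kappa x}{4\tau}\Big)\prod_{j,l}\mathsf S(\mu_j-\mu'_l-i0),\qquad x=\sigma(\mu)-\sigma(\mu'),\quad C_m\ne0.
\]
\end{enumerate}
\end{theorem}

Here $X$ is the exponential of an end coordinate of the open $q$-Toda chain, and $\varphi_\mu$ is its Baxter operator. Both are transported by the $b$-Whittaker transform, $b^2=\hbar$, which is unitary by \cite[Theorem 1.1]{SS18}. Part (a) is the dual Toda equation \cite{KLS02}, \cite[\S4]{SS19}, and part (b) is the Cauchy--Littlewood identity of \cite{SS18}. We have rescaled the variables by $2\pi b$ and multiplied the Whittaker functions by a Gaussian phase.

By (b), the pair $(\varphi_\mu,X)$ is irreducible. By Proposition \ref{PropChain}, it is the pair $(Q,X)$ on $\T_{m'}$ for some $m'\le m$, where $\gamma'$ is trivial because no mass is constant. Different $m$ give different $m'$, so $m'=m$. From now on we identify the two models and write $Q=\varphi_\mu$.

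In Proposition \ref{PropChain}, put $\theta=\exp(i\sum z_j^2/4\pi\hbar)$, $E_r=\theta^rE\theta^{-r}$ and $F_r=\theta^{-r}F\theta^r$. This agrees with the earlier meaning of $E_1$ and $F_1$. Indeed, by \eqref{phi}, $\gamma(u)K^{-iu/2\pi\hbar}$ tends to $\theta$ up to a phase as $u\to\infty$. For real $w=(w_1,\dots,w_n)$ and $\gamma^w=\prod_s\gamma(w_s)$, induction gives
\begin{equation}\label{modes}
\gamma^wE(\gamma^w)^*=\mathop{\bp}_{r=0}^n\,e_r(e^{w_1},\dots,e^{w_n})E_r,
\end{equation}
where $e_r$ is the elementary symmetric function.

For mass sets $v,\nu$ with $\nu$ real, put $\Gamma(v,\nu)=\prod_{i,s}\varphi(v_i-\nu_s)$. On $\T_m$, put $Q^w=\prod_j\varphi_w(\mu_j)$ for any mass set $w$. By \eqref{phi}, $\varphi_{-\mu}(u)$ equals $\theta K^{-iu/2\pi\hbar}Q(-u)^*$ up to a phase. This has two consequences. First,
\begin{equation}\label{inv}
\Gamma(v,\mu)Y_{|v|-1}\Gamma(v,\mu)^*=e^{\sigma(v)}(Q^{-v})^*Y_{-1}Q^{-v}.
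\end{equation}
Second, $X$ is lowering for $\varphi_{-\mu}$. So by Proposition \ref{PropChain} there is a unitary on $\T_m$ with
\begin{equation}\label{refl}
(-\mu,X)\longmapsto(\mu,Y).
\end{equation}

Let $V_k(u)=\varphi(x_{2m-1}+u)\cdots\varphi(x_{k+1}+u)$. This is a limit of conjugates of $Q$, so it is a mass family with real masses. Let $H^k_l$ be the $l$-th elementary symmetric function of their exponentials.

\begin{lemma}\label{LemHam}
We have $H^k_l=\bp_I\exp(\sum_{i\in I}x_i)$, where $I$ runs over the $l$-element subsets of $\{k+1,\dots,2m-1\}$ without neighbours. In particular $K=e^{\sigma(\mu)}=e^{y_1+y_3+\dots+y_{2m-1}}$.
\end{lemma}
\begin{proof}
Denote the right hand side by $\tilde H^k_l$, and take an auxiliary pair $x\rhd p$. By \eqref{modes}, $V_k(x)e^pV_k(x)^*=\bp_lH^k_l\otimes e^{p+lx}$. On the other hand, conjugation by $\varphi(x_{k+1}+x)$ turns $e^p$ into $e^p\bp e^{p+x+x_{k+1}}$, and the second summand commutes with $x_{k+2}+x$. By induction the same operator equals $\bp_l\tilde H^k_l\otimes e^{p+lx}$.

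Translating $x$ shows that the forms of $H^k_l$ and $\tilde H^k_l$ agree on the intersection over $l$ of the form domains, which is the same for both families. This intersection is a form core for $H^k_l$, since these operators commute. It is a form core for $\tilde H^k_l$ by Gaussian smoothing with Weyl operators.
\end{proof}

\section{Gelfand--Tsetlin models}

\subsection{The relations at one and two nodes}
\begin{lemma}\label{LemSerre}
Let $n\ge1$, let $\nu$ be the masses of $Q$ on $\T_n$, let $\gamma$ be a mass family on $\M$, and let $E$ be positive on $\M$. Put $B=\gamma^\nu(1\otimes E)(\gamma^\nu)^*$ on $\T_n\otimes\M$.
\begin{enumerate}
\item If $S(Y\otimes1,B)$ holds, then $E$ is raising for $\gamma$.
\item If $(\gamma,E)$ is the pair $(Q,X)$ on $\T_m$, then $S(Y\otimes1,B)$ holds.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Conjugate by Weyl operators on $\T_n$ which fix $x_0,x_1$ and send the other $x_i$ to $-\infty$. By Lemma \ref{LemLim}, $\gamma^\nu$ tends to $\gamma(x_1)$. So we may assume $B=\gamma(x_1)E\gamma(x_1)^*$.

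Let $C$ be as in \eqref{serre}, and put $B_1=C\star Y^{-1}$. By \eqref{rules}, $\Phi(bB)\Phi(bB_1)^*$ commutes with $Y$. Conjugating by $Y^{it}$ and letting $t\to-\infty$ shows that it equals $\Phi(bE)$. So $\Phi(bB)=\Phi(bE)\Phi(bB_1)$. Hence $B_1$ commutes with $x_1$, and as $Y\rhd B_1$ we get $B_1=e^{x_1}\otimes E_1$ for a positive $E_1$. From $C\rhd B$ and $C\rhd B_1$ we get $C\rhd E$. Since $Y$ commutes with $E$, this means $E_1\rhd E$. Thus $\gamma(u)E\gamma(u)^*=E\bp e^uE_1$.

(2) We may assume $m\ge1$. Put $B^k_r=\bp_lH^k_l\otimes X_{r+l}$. By \eqref{modes}, this is the conjugate of $X_r$ by $\prod_jV_k(\mu_j)$. So $B=B^0_0$ and $B^k_{r+1}\rhd B^k_r$. By Lemma \ref{LemHam},
\[
B^k_r=B^{k+1}_r\bp P^k_r,\qquad P^k_r=e^{x_{k+1}}B^{k+2}_{r+1},
\]
where $e^{x_i}=0$ for $i\ge2n$. We claim that $P^k_r\rhd B^{k+1}_r$, and argue by descending induction on $k$. We have $P^k_r\rhd B^{k+2}_r$, so we need $P^k_r\rhd P^{k+1}_r$. As $x_{k+1}\rhd x_{k+2}$, it suffices that $P^{k+1}_r=e^{x_{k+2}}B^{k+3}_{r+1}$ commutes with both summands of $B^{k+2}_{r+1}=B^{k+3}_{r+1}\bp P^{k+2}_{r+1}$. This is clear for the first summand. For the second, the relations $x_{k+2}\rhd P^{k+2}_{r+1}$ and $P^{k+2}_{r+1}\rhd B^{k+3}_{r+1}$ cancel each other. The case $k=r=0$ is \eqref{std}.
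\end{proof}

\begin{lemma}\label{LemEF}
Let $m\ge1$, and let $w$ be a mass set of size $2m$. Then the quadruple $(Q^wX_{-1}(Q^w)^*,\,Y,\,e^{\sigma(w)}K,\,K^{-1})$ on $\T_m$ satisfies \textup{(R4)}.
\end{lemma}
\begin{proof}
First let $w$ be real. Put $\zeta_k=y_0-y_1+y_2-\dots-y_{2k-1}$ and $Z=\bp_{k=1}^me^{\zeta_k}$. We conjugate $Z$ by the factors of $Q(u)$, starting with the last one. The factor $\varphi(y_{2k-1}+u)$ creates the summand $e^{u+\zeta_{k-1}+y_{2k-2}}$, and for $k>1$ the factor $\varphi(y_{2k-2}+u)$ absorbs it again. What remains is $Z\bp e^uX$. Since $X\rhd Z$ and $K\rhd Z$, we get $Z=X_{-1}$. Note that $e^{\zeta_m}=K^{-1}\star Y^{-1}$, and that the other summands of $Z$ commute with $Y$.

Next, let $k\le2m-1$. We claim that the conjugate of $X$ by $k$ operators $Q(w_i)$ is the form sum of $e^{\sum w_i+y_0+\dots+y_k}$ and an operator affiliated with $W^*(y_0,\dots,y_{k-1})$. Indeed, in the next conjugation the factors of index above $k+1$ act trivially. The factor of index $k+1$ creates the next monomial, which commutes with the remaining factors.

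Now iterate $Q(u)ZQ(u)^*=Z\bp e^uX$. We find
\[
Q^wX_{-1}(Q^w)^*=Z'\bp K^{-1}\star Y^{-1}\bp e^{\sigma(w)}K\star Y^{-1},
\]
with $Z'$ commuting with $Y$. Since $Y\rhd K$, \eqref{EF} follows from \eqref{rules}.

For a pair of masses $x\pm\zeta$ with $x$ real, the operator $Q(x+\zeta)Q(x-\zeta)$ is bounded, invertible and holomorphic in $\zeta$ on $|\Im\zeta|<\kappa$. So (R4), written with $(Q^w)^{-1}$ in place of $(Q^w)^*$, continues from real to imaginary $\zeta$, one pair at a time.
\end{proof}

\subsection{The models}
Let $m_1,\dots,m_{N-1}\in\N$ and $m_0=m_N=0$. Assume that the numbers
\[
f_0=1-m_1,\qquad f_j=2m_j-m_{j-1}-m_{j+1}\quad(1\le j<N)
\]
are non-negative. In particular $m_{j+1}\le m_j+1$, and either all or none of $m_1,\dots,m_{N-1}$ vanish. Let $\T_{\mathbf m}=\bigotimes_j\T_{m_j}$, with masses $\mu^j$ in the $j$-th factor. Let $z^0,\dots,z^{N-1}$ be the masses of commuting mass families on a space $\M_{\mathbf m}$, with $|z^j|=f_j$.

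\begin{defn}
Put $c_j=\exp\sum_{i<j}\sigma(z^i)$ and $v^j=\mu^{j+1}\cup z^j$. The \emph{model} on $\T_{\mathbf m}\otimes\M_{\mathbf m}$ is
\[
\begin{gathered}
D_j=c_je^{\sigma(\mu^j)-\sigma(\mu^{j-1})},\qquad E_j=\Gamma(\mu^j,\mu^{j-1})X\,\Gamma(\mu^j,\mu^{j-1})^*,\\
F_j=c_j\,\Gamma(v^j,\mu^j)Y_{|v^j|-1}\Gamma(v^j,\mu^j)^*,
\end{gathered}
\]
where $X$ and $Y$ act on the $j$-th factor.
\end{defn}

\begin{prop}\label{PropModel}
Every direct sum of models is a positive system. Its operators generate
\[
\textstyle\bigoplus_{\mathbf m}\Bc(\T_{\mathbf m})\bar\otimes W^*(z^0,\dots,z^{N-1}).
\]
If $D_N$ and $F_{N-1}$ are omitted, they generate $\mathcal P=\bigoplus_{\mathbf m}\Bc(\T_{\mathbf m})\bar\otimes W^*(z^0,\dots,z^{N-2})$. If $D_N$ and $E_{N-1}$ are omitted, they generate $\Gamma\mathcal P\Gamma^*$, where $\Gamma=\Gamma(z^{N-1},\mu^{N-1})$.
\end{prop}
\begin{proof}
(R1) is clear. In (R2), the only non-trivial pair is $E_{j+1},F_j$. Conjugation by $\Gamma(\mu^{j+1},\mu^j)^*$ places these two operators on different tensor factors. For (R3), conjugate away $\Gamma(\mu^j,\mu^{j-1})$, which commutes with $E_{j+1}$. Then $S(E_j,E_{j+1})$ is Lemma \ref{LemSerre}(2) combined with \eqref{refl}. The relation for the $F_j$ is its anti-unitary image. For (R4), use \eqref{inv} and conjugate by $\theta^{-1}Q^{-v^j}$. The result is Lemma \ref{LemEF} with $w=-(\mu^{j-1}\cup v^j)$, after rescaling $a$ by $c_{j+1}e^{\sigma(\mu^{j+1})}$.

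We prove the remaining claims by induction on $N$, the case $N=1$ being trivial. The generators of the subsystem of size $N-1$ form a model with top masses $v^{N-2}$. So they generate the full algebra on the lower tensor factors, together with $z^0,\dots,z^{N-3}$ and $v^{N-2}$. Adding $E_{N-1}$ amounts to adding $X$ on the last factor, and Proposition \ref{PropChain} gives $\mathcal P$. The claim for $F_{N-1}$ follows in the same way.

Finally, an operator commuting with $\mathcal P$ has the form $1\otimes U$. If it also commutes with $\Gamma\mathcal P\Gamma^*$, then $\Gamma^*U\Gamma$ does not depend on $\mu^{N-1}$. Sending all of these variables, or all but one, to $+\infty$ shows that $U$ commutes with $\varphi_{z^{N-1}}$.
\end{proof}

\section{Rigidity at the last node}

\begin{defn}
A \emph{node of level $n$} consists of
\begin{itemize}
\item a mass family $\gamma=\varphi_z$ on $\M$ with $f\le n+1$ masses,
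\item a raising operator $E$ and a lowering operator $F$ with $F\rhd K\rhd E$, where $K=e^{\sigma(z)}$,
\item strictly positive operators $c,d$ commuting with these and with each other,
\end{itemize}
such that $(\gamma^wE(\gamma^w)^*,F,ce^{\sigma(w)}K,dK^{-1})$ satisfies (R4) for all $w\in\R^n$.
\end{defn}

This notion is invariant under duality, and under the anti-unitary exchange of $E$ and $F$.

\begin{theorem}\label{TheoNode}
Every node has the form $\M=\bigoplus_m\T_m\otimes\M_m$, with
\[
\gamma=Q\otimes\varphi_y,\qquad E=X,\qquad F=ce^{\sigma(y)}\Gamma(v,\mu)Y_{|v|-1}\Gamma(v,\mu)^*,\qquad d=ce^{2\sigma(y)+\sigma(v)}.
\]
Here $y$ and $v$ are the masses of mass families on $\M_m$ which are central in the von Neumann algebra of the node, with $|y|=f-m$ and $|v|=2m-n$.
\end{theorem}

The proof occupies this section. By disintegration we may assume that the node is irreducible, so that $c,d$ are scalars. We must then show that $\M=\T_m$ and that the formulas hold. If $E=F=0$, then (R4) gives $n=0$ and $d=cK^2$, and we are done. In particular we may assume $f\ge1$.

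\subsection{Test vectors}
Proposition \ref{PropChain} gives two decompositions of $\M$. In the first, $E=X\otimes1$, and $z$ splits into \emph{moving} masses $\mu$ and \emph{frozen} masses $y$. In the second, $F=\bar X\otimes1$, with moving masses $\lambda$ and frozen masses $y'$. At this point the two splittings are unrelated.

Let $\Sc_E$ be the $*$-algebra of operators which act on each summand of the first decomposition by a kernel $h(\mu,\mu',y)$, where $h$ is a test function symmetric in each group of variables. Define $\Sc_F$ in the same way. Elements of $\Sc_E\M$ and $\Sc_F\M$ are called \emph{$E$-test} and \emph{$F$-test vectors}.

Number the masses $z_1,\dots,z_f$ by a Borel rule, and put $a_j=e^{z_j}$. For an $E$-test vector $\xi$, let $E^{(j)}\xi$ be $\alpha_iT_i\xi$ where $z_j$ is the moving mass $\mu_i$, and zero where $z_j$ is frozen. Define $F^{(j)}$ similarly, with $\bar\alpha_iT_i^{-1}$. By Theorem \ref{TheoToda}(a), for a symmetric test function $g$,
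\begin{equation}\label{Eg}
E_r\,g(z)\xi=\sum_j(qa_j)^r(T_jg)(z)E^{(j)}\xi .
\end{equation}

Write $\Psi=\Phi(F)$. For a test function $G(z,z')$, write $G=\int g_s(z)g'_s(z')ds$ by Fourier expansion, and put $\Psi[G]=\int g_s(z)\Psi g'_s(z)ds$. In the second decomposition, this bounded operator has the kernel $k(\lambda,\lambda')G(\lambda\cup y',\lambda'\cup y')$. Primes on $a_l$, $K$ and $T_l$ will refer to the variables $z'$.

Test vectors lie in the domains of all $E_r$ and of $K^{\pm1}$. So we can pair \eqref{EF}, for $a=1$, with two $E$-test vectors $\xi,\xi'$, and compare coefficients of $e_r(e^w)$ using \eqref{modes}. Put $c'=c$ if $n=f-1$, and $c'=0$ otherwise. Put $t_j=qa_j$ and $t'_l=q^{-1}a'_l$. Using \eqref{Eg}, we obtain for $0\le r<f$ and for $G$ symmetric in $z$ and in $z'$:
\begin{multline}\label{window}
\sum_j\langle E^{(j)}\xi,\Psi[T_j^{-1}(t_j^rG)]\xi'\rangle-\sum_l\langle\xi,\Psi[T'_l(t_l'^{\,r}G)]E^{(l)}\xi'\rangle\\
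=\langle\xi,\Psi[(\delta_{r,0}\,d/K'-\delta_{r,f-1}\,c'K)G]\xi'\rangle .
\end{multline}

\subsection{The quantum determinant}
For $t\in\R^\times$, put
\[
\omega_j=\prod_{i\ne j}\Big(1-\frac t{qa_i}\Big)(a_i-a_j),\qquad\omega_0=\frac dt\prod_i\Big(1-\frac t{qa_i}\Big)+c'\prod_i(t-qa_i).
\]
For an $E$-test vector $\xi$ and an $F$-test vector $\zeta$, define
\[
\Pb(\xi,\zeta)=\sum_{j=1}^f\langle E^{(j)}\xi,\omega_jF^{(j)}\zeta\rangle+\langle\xi,\omega_0\zeta\rangle .
\]
This is a Laurent polynomial in $t$. The anti-unitary exchange of $E$ and $F$ preserves it, up to exchanging its two arguments.

\begin{lemma}\label{LemSym}
For $B\in\Sc_F$ and $E$-test vectors $\xi,\xi'$, we have $\Pb(\xi,B\xi')=\overline{\Pb(\xi',B^*\xi)}$.
\end{lemma}
\begin{proof}
We first treat $B=\Psi[G]$, where $F^{(j)}B$ and $F^{(l)}B^*$ are defined by shifting the kernel. For masses which are moving for $F$, Theorem \ref{TheoToda}(b) gives
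\begin{equation}\label{CD}
\bar\alpha_jT_j^{-1}k=-\frac{q\prod_l(a_j-a'_l)}{a_j\prod_{i\ne j}(a_j-a_i)}\,k,\qquad\alpha'_lT'_lk=\frac{K'}K\,\frac{q\prod_j(a'_l-a_j)}{a'_l\prod_{i\ne l}(a'_l-a'_i)}\,k .
\end{equation}
The products may be taken over all masses, because the frozen ones cancel. For a frozen mass, the numerator vanishes on the support of the kernel.

Put $\Pi(x)=\prod(x-t_j)$ and $\Pi'(x)=\prod(x-t'_l)$, and consider the Bezoutian
\[
p(x)=\frac{\Pi(x)\Pi'(t)-\Pi(t)\Pi'(x)}{x-t}=\sum_{r=0}^{f-1}p_rx^r .
\]
Apply \eqref{window} to $K^{-1}p_rG$ and sum over $r$. We have
\begin{align*}
T_j^{-1}\big(K^{-1}p(t_j)\big)&=q^{2-f}K^{-1}\prod_l(a_j-a'_l)\prod_{i\ne j}(t-qa_i),\\
T'_l\big(K^{-1}p(t'_l)\big)&=-q^fK^{-1}\prod_j(a'_l-a_j)\prod_{i\ne l}(t-q^{-1}a'_i).
\end{align*}
By \eqref{CD}, the operators on the left of \eqref{window} become $-\omega_jF^{(j)}B$ and $-(\omega_lF^{(l)}B^*)^*$. On the right, $dp_0/KK'-c'p_{f-1}$ produces $\omega_0B-B\omega_0^*$. This is the asserted identity for $B=\Psi[G]$.

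For a kernel $H$ on the summand with $m$ moving masses for $F$, let $I_m(H)$ be the difference of the two sides of the lemma. We have shown $\sum_mI_m(kG)=0$. We prove by descending induction on $m$ that $I_m(kG)=0$ for all $G$, and that $I_m(H)=0$ for all test kernels $H$.

Put $R(S,S')=\prod_{s\in S,s'\in S'}(s-s')$. Take a test function $h$, symmetric in each of four groups of variables, and form the Sylvester sum
\[
G=\sum_{S,S'}h(S,S',z\setminus S,z'\setminus S')\,R(S,S')\frac{R(S,z'\setminus S')R(S',z\setminus S)}{R(S,z\setminus S)R(S',z'\setminus S')}
\]
over the $m$-element subsets $S\subseteq z$ and $S'\subseteq z'$. The poles cancel by symmetry, so $G$ is a test function. A term survives only if $S$ avoids $z'$ and $S'$ avoids $z$. So $G$ restricts to $R(\lambda,\lambda')h(\lambda,\lambda',y',y')$ on the $m$-th summand, and to zero on the lower ones. By the induction hypothesis, $I_m(kRh)=0$.

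The kernels in this identity are regular, and they involve $h$ only at real $(\lambda,\lambda')$ and at the shifts of these by $T_j^{-1}$ and $T'_l$. Approximating by Gaussian convolution, we may allow any $h$ which is holomorphic, with Gaussian decay, on a convex tube around these points. The choice $h=H/kR$ is allowed since $2\pi\hbar<2\kappa$, and it gives $I_m(H)=0$. The choice $h=G/\prod(\lambda_j-\lambda'_l-i\epsilon)$ gives $I_m(kG)=0$ as $\epsilon\downarrow0$. Here the operators converge weakly, because their kernels converge as distributions and the Schur multipliers $x/(x-i\epsilon)$ are uniformly bounded.
\end{proof}

\begin{lemma}\label{LemScalar}
There is a Laurent polynomial $P(t)=d/t+\dots+c't^f$ with $\Pb(\xi,\zeta)=P(t)\langle\xi,\zeta\rangle$.
\end{lemma}
\begin{proof}
Fix $t$. For $A\in\Sc_E$ and $B\in\Sc_F$, let $A\circ B$ be the bounded operator defined by the form $\Pb(A^*\cdot,B\,\cdot)$, and put $B\circ A=(A^*\circ B^*)^*$. Lemma \ref{LemSym} and its anti-unitary image say
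\[
(A\circ B)A'=A(B\circ A'),\qquad(B\circ A)B'=B(A\circ B').
\]
Let $W$ be an alternating word in $\Sc_E$ and $\Sc_F$ of length at least two. By these identities, the operator $W^\circ$ obtained by inserting $\circ$ at one junction does not depend on the junction. Therefore $W_1^\circ W_2=W_1W_2^\circ$ and $(W^\circ)^*=(W^*)^\circ$.

These words span a $*$-algebra $\mathcal A$, which is irreducible because its strong closure contains $\Sc_E$ and $\Sc_F$. The rule $W\eta\mapsto W^\circ\eta$ defines a symmetric operator on $\mathcal A\M$ which commutes with $\mathcal A$. The projection onto the closure of its graph commutes with $\mathcal A\oplus\mathcal A$, so the operator is a scalar $P(t)$. The extreme coefficients are read off from $\omega_0$.
\end{proof}

\subsection{Proof of Theorem \ref{TheoNode}}
\emph{The frozen masses.} Let $y_1$ be a frozen mass for $E$. Functions of $y_1$ preserve $E$-test vectors and commute with the $E^{(j)}$. So we may substitute $t=qe^{y_1}$ in Lemma \ref{LemScalar}, coefficient by coefficient. This kills $\omega_0$, and it kills $\omega_j$ on the range of $E^{(j)}$. Hence $P(qe^{y_1})=0$. The same holds for the frozen masses of $F$.

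As $P\neq0$, all frozen masses lie in a fixed finite set, which the moving masses avoid almost surely. So the two families of frozen masses coincide. This common family commutes with $E$ and $F$, and is therefore a scalar $\varphi_y$. Replacing $(\gamma,c,d)$ by $(Q,ce^{\sigma(y)},de^{-\sigma(y)})$, we obtain an irreducible node without frozen masses. So we may assume $f=m\ge1$ and
\[
\M=\T_m\otimes\M_m,\qquad E=X\otimes1,\qquad F=U(\bar X\otimes1)U^*,
\]
where $U=U(\mu)$ is a unitary-valued function.

\emph{The difference equation.} Let $u(\mu)$ be a matrix coefficient of $U$. Apply Lemma \ref{LemScalar} to $\xi=g\otimes\eta$ and $\zeta=U(g'\otimes\eta')$. We get
\[
\int u\rho\,\Big(\sum_j\prod_{i\ne j}\frac{a_j(a_i-t/q)}{a_j-a_i}\,T_j^{-1}h+(\omega_0-P(t))h\Big)d\mu=0
\]
for all symmetric test functions $h$. By symmetrization it holds for all test functions. Substitute $t=qa_1$, applying the coefficient of $t^k$ to $(qa_1)^kh$. Then $\omega_0$ and the terms with $j\neq1$ vanish, and we are left with
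\[
\int u\,(q^{-1}a_1)^{m-1}T_1^{-1}(\rho h)\,d\mu=\int u\,P(qa_1)\rho h\,d\mu .
\]
So for almost all $\mu_2,\dots,\mu_m$, the function $u$ continues meromorphically in $\mu_1$ and satisfies
\begin{equation}\label{diff}
(qa_1)^{m-1}T_1u=P(qa_1)u .
\end{equation}
Its poles in the strip $0<\Im\mu_1<2\pi\hbar$ lie on the lines $\Re\mu_1=\mu_i$, $i\ne1$. The dual node gives a dual equation for the same $u$.

Since $\hbar$ is irrational, these two equations have at most one meromorphic solution $u_0$, up to a scalar. As $u_0$ does not depend on $\mu_2,\dots,\mu_m$, it has no poles in the strip. By symmetry, every matrix coefficient of $U$ is a multiple of $\prod_ju_0(\mu_j)$. So $\M_m=\C$ by irreducibility, and we may take $u_0$ unimodular on $\R$. By \eqref{diff}, it has no poles in the upper half plane.

The function $e^{imx^2/4\pi\hbar}d^{-ix/2\pi\hbar}/u_0(x)$ now satisfies the assumptions of Lemma \ref{LemMass}, with the polynomial $tP(t)/d$. So it is a multiple of $\varphi_w$ for a mass set $w$, and
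\begin{equation}\label{Fform}
F=d\,(Q^w)^*F^\circ Q^w,\qquad F^\circ=\theta^m\bar X\theta^{-m}.
\end{equation}
The operator $F$ determines $U$ up to a constant, and hence it determines $w$.

\emph{The number of masses.} If $n=m-1$, then the top coefficient of $P$ gives $|w|=m+1$ and $c=de^{\sigma(w)}$. In general, fix $w'\in\R^{n-m+1}$ and replace $(F,c)$ by $((Q^{w'})^*FQ^{w'},ce^{\sigma(w')})$. This is a node of level $m-1$ with mass set $w\cup w'$. Hence $|w|=2m-n$ and $c=de^{\sigma(w)}$ in all cases.

Finally, by Lemma \ref{LemEF} conjugated by $\theta$, the triple $(Q,X,Y_{-1})$ is a node of level $2m$ with $c=d=1$. For this node $w$ is empty, so $F^\circ=Y_{-1}$. Theorem \ref{TheoNode} now follows from \eqref{Fform} and \eqref{inv}, with $v=-w$. \qed

\section{The unitary dual}

\begin{theorem}\label{TheoMain}
Every positive system is unitarily equivalent to a direct sum of models.
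\end{theorem}
\begin{proof}
We use induction on $N$. For $N=1$, take $z^0=\log D_1$. For $N\ge2$, write the subsystem of size $N-1$ as a direct sum of models.

By (R1) and (R2), $F_{N-1}$ commutes with the algebra $\mathcal P$ that Proposition \ref{PropModel} attaches to this subsystem, and $E_{N-1}$ commutes with $\Gamma\mathcal P\Gamma^*$. The product $D_1\cdots D_N$ commutes with everything. So we may restrict to one summand $\T_{\mathbf m}\otimes\M$. Put $n=m_{N-2}$ and $\nu=\mu^{N-2}$. Let $\gamma=\varphi_z$ be the top mass family of the subsystem, and $K=e^{\sigma(z)}$. Then
\[
F_{N-1}=1\otimes F,\quad E_{N-1}=\gamma^{-\nu}(1\otimes E)(\gamma^{-\nu})^*,\quad D_{N-1}=cKe^{-\sigma(\nu)},\quad D_N=dK^{-1},
\]
where $c=c_{N-2}$ and $d$ commute with everything. The lower masses commute with $E$ and $F$. By (R1), $F\rhd K\rhd E$.

We claim that $(\gamma,E,F,c,d)$ is a node of level $n$. The number of masses is $1$ if $N=2$, and $2m_{N-2}-m_{N-3}\le n+1$ otherwise. Relation (R4) holds for almost all $w=-\nu$, hence for all $w$ by continuity. It remains to see that $E$ is raising and $F$ is lowering.
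\begin{itemize}
\item If $N=2$, then $\gamma(u)=\Phi(e^uK)$, and this is \eqref{rules}.
\item If $N>2$ and $n=0$, then $K=1$, which forces $E=F=0$.
\item If $n\ge1$, conjugate $S(E_{N-2},E_{N-1})$ by $\Gamma(\nu,\mu^{N-3})^*$ and use \eqref{refl}. Then $E$ is raising by Lemma \ref{LemSerre}(1). The statement for $F$ is the anti-unitary image of this argument, applied after conjugating by $(\gamma^{-\nu})^*$.
\end{itemize}

Now apply Theorem \ref{TheoNode}. Its formulas are those of the model with $m_{N-1}=m$, $z^{N-2}=y$ and $z^{N-1}=v$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem \ref{TheoMain} and Proposition \ref{PropModel}, the irreducible positive systems are the models with $\M_{\mathbf m}=\C$. They are pairwise inequivalent, since the algebra generated by a direct sum of models contains all the masses.

The integers $f_j\ge0$ which arise from some $\mathbf m$ are exactly those with $\sum_j(N-j)f_j=N$. Indeed, given the $f_j$, the recursion for the $m_j$ yields $m_N=N-\sum_j(N-j)f_j$, and if $m_N=0$ then all $m_j\ge0$ by concavity. Attach to a model the multiset of pairs $(N-j,x)$ with $x\in z^j$. Then
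\[
D_1\cdots D_N=c_1\cdots c_N=\exp\sum_in_iz_i .
\]
We conclude by Theorem \ref{TheoPres}.
\end{proof}

We end with three consequences, which are immediate from Theorem \ref{TheoMain}, Proposition \ref{PropModel} and the formulas for the models.

\begin{cor}
Let $\hbar>0$ be irrational.
\begin{enumerate}
\item The quantum group $SL^+_\hbar(N,\R)$ is of type I.
\item Every irreducible unitary representation remains irreducible under the mirabolic generators, that is, when $F_{N-1}$ is omitted.
\item The restriction of $\{(n_i,z_i)\}_{i=1}^k$ to the positive system of size $N-1$ is the multiplicity free direct integral of the systems
\[
\{(n_i-1,z_i)\mid n_i>1\}\cup\{(1,\mu_1),\dots,(1,\mu_{k-1})\},\qquad\mu\in\R^{k-1}/S_{k-1},
\]
with respect to Lebesgue measure.
\end{enumerate}
\end{cor}

\end{document}
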